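# The deformed Harish-Chandra homomorphism for all cyclically graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oblomkov proved that the radial parts of invariant differential operators on the cyclic quiver form a spherical rational Cherednik algebra. We prove this for every Vinberg θ-representation and every radial part map. The main step is a Chevalley restriction theorem for $V\oplus V^*$. This answers two questions of Bellamy, Levasseur, Nevins and Stafford, and proves the Bulois–Lehn–Lehn–Terpereau conjecture for all θ-representations.

## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra, $\theta$ an automorphism with $\theta^m=1$, and $\zeta$ a primitive $m$-th root of unity. A subscript $j$ denotes the $\zeta^j$-eigenspace of $\theta$. Let $G$ be the connected subgroup of the adjoint group with Lie algebra $\mathfrak g_0$. Its representation on $V=\mathfrak g_1$ is called a *θ-representation*. The Killing form $(\,,)$ identifies $V^*$ with $\mathfrak g_{-1}$.

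Fix a Cartan subspace $\mathfrak c\subset V$, that is, a maximal subspace of commuting semisimple elements, and put $r=\dim\mathfrak c$. By Vinberg [Vi], $W=N_G(\mathfrak c)/Z_G(\mathfrak c)$ is a complex reflection group, and restriction gives $\mathbb C[V]^G\cong\mathbb C[\mathfrak c]^W$. We identify $\mathfrak c^*$ with the degree $-1$ part of the centre of the centralizer of $\mathfrak c$.

Let $\mathfrak c^{\rm reg}$ be the complement of the mirrors of $W$. Let $H^{\rm sph}_\kappa\subset D(\mathfrak c^{\rm reg})^W$ be the spherical rational Cherednik algebra with parameter $\kappa$, embedded by Dunkl operators [EG].

**Definition.** A *radial part map* is an algebra homomorphism $\varrho:D(V)^G\to D(\mathfrak c^{\rm reg})^W$ such that $\varrho(f)=f|_{\mathfrak c}$ for all $f\in\mathbb C[V]^G$.

The cyclic quiver with $\ell\ge2$ vertices and dimension vector $n\delta$ comes from an inner grading of $\mathfrak{sl}_{n\ell}$, with $W=G(\ell,1,n)$. Oblomkov's maps $\mathfrak R^{tw}_{k,c}$ are radial part maps for all $k,c$. So are the maps $\mathrm{rad}_\varsigma$ of [BLNS], which come from twisting invariant functions by powers of the factors of the discriminant.

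### Previous results

For $m=1$, surjectivity of Harish-Chandra's homomorphism is due to Wallach [Wa] and Levasseur–Stafford [LS]. Its deformation for $\mathfrak{gl}_n$ is due to Etingof–Ginzburg [EG]. Oblomkov [Ob] found the image of $\mathfrak R^{tw}_{k,c}$, Gordon [Go] found the kernel, and [EGGO] treats the other affine quivers.

The most general result for θ-representations is [BLNS, Theorems 1.1 and 1.2]. For any polar representation, the image of $\mathrm{rad}_\varsigma$ lies in some $H^{\rm sph}_{\kappa(\varsigma)}$. Equality is proved there in four cases:

- the algebra is simple;
- $V$ is a symmetric space;
- $W$ is a Weyl group without factors of type $E$ or $F$;
- $r\le1$.

The authors ask whether, for all θ-representations, $\mathrm{rad}_\varsigma$ is surjective, and whether the restriction map
$$\mathrm{res}:\mathbb C[V\oplus V^*]^G\longrightarrow\mathbb C[\mathfrak c\oplus\mathfrak c^*]^W$$
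is surjective. The second assertion is also part of [BLLT, Conjecture 1.1].

Surjectivity of res is known for $m=1$ (Joseph [Jo]), for $m=2$ (Tevelev [Te]), for quivers (Crawley-Boevey [CB]), and for $r\le1$. It is also known when a general point of $V$ has a closed orbit and a finite stabilizer [BLLT, Theorem 1.2]. The preprint [Ka] announces a restriction theorem for polar representations and, from it, a case of that conjecture. We do not use it.

### New results

**Theorem 1.** Let $\varrho$ be any radial part map of any θ-representation, and let $R$ be its image.

1. For the order filtration, $\operatorname{gr}R=\mathbb C[\mathfrak c\oplus\mathfrak c^*]^W$. Every element of $R$ has a preimage of the same order.
2. If $R\subset H^{\rm sph}_\kappa$, then $R=H^{\rm sph}_\kappa$. In particular $\mathrm{rad}_\varsigma$ is surjective for every $\varsigma$.
3. There always exist a parameter $\kappa$ and a closed regular 1-form $\gamma$ on $\mathfrak c^{\rm reg}/W$ such that $R=\psi^{-1}H^{\rm sph}_\kappa\psi$, where $\psi=\exp\int\gamma$.

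**Theorem 2.** For every θ-representation, res is surjective. Its kernel consists of the invariants vanishing on the zero set of $\mu(x,y)=[x,y]$. Thus
$$(\mu^{-1}(0)/\!\!/G)_{\rm red}\cong(\mathfrak c\oplus\mathfrak c^*)/W.$$

There is no hypothesis on stability, stabilizers or parameters. Apart from the explicit values of $\kappa$ and $\psi$, Oblomkov's theorem is the case $\varrho=\mathfrak R^{tw}_{k,c}$ of Theorem 1. The new cases include orthogonal and symplectic cyclic quivers with arbitrary dimension vectors. They also include exceptional representations such as $SL_3\times E_6$ on $\mathbb C^3\otimes\mathbb C^{27}$. We make no claim about polar representations that are not θ-representations.

The proof does not use the tables of gradings and their Weyl groups. In type $E$ we show that only three positions of $\mathfrak c$ need attention. We then construct the missing invariants by inserting $G$-equivariant operators into traces.

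## 2. Preliminaries

Write $\mu_e$ for the group of $e$-th roots of unity and $\omega$ for a primitive cube root of unity. We use the following facts from [Vi]:

- Cartan subspaces are $G$-conjugate, and Jordan decomposition preserves $V$.
- An element of $V$ is semisimple exactly when its orbit is closed, and nilpotent exactly when its orbit closure contains $0$.
- There are finitely many nilpotent orbits.

We also use Kac's description of automorphisms of finite order [Kac, Chapter 8], and Steinberg's theorem that such an automorphism of a simply connected semisimple group has connected fixed group [St].

### 2.1. The centralizer of $\mathfrak c$

Let $\mathfrak l=\mathfrak z\oplus\mathfrak l'$ be the centralizer of $\mathfrak c$, with centre $\mathfrak z$ and derived algebra $\mathfrak l'$. Put $\mathfrak q=\mathfrak l^\perp$. By maximality of $\mathfrak c$, we have $\mathfrak z_1=\mathfrak c$, and $\mathfrak l'_1$ consists of nilpotent elements. Hence
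$$\dim\mathfrak s_1\le\dim\mathfrak s_0\quad\text{for every θ-stable ideal }\mathfrak s\subset\mathfrak l'.\tag{1}$$

For general $x\in\mathfrak c$ we have $[\mathfrak g_0,x]=\mathfrak q_1$, and $V=\mathfrak c\oplus\mathfrak l_1'\oplus\mathfrak q_1$. So every $f\in\mathbb C[V]^G$ satisfies
$$f(x+u)=f(x),\qquad df_x\in\mathfrak c^*\qquad(x\in\mathfrak c,\ u\in\mathfrak l_1').\tag{2}$$

Choose a θ-stable Cartan subalgebra $\mathfrak t\subset\mathfrak l$. Let $\Delta$ be the root system of $(\mathfrak g,\mathfrak t)$, and put $\sigma=\theta|_{\mathfrak t}$. Then $\mathfrak c=\mathfrak t_1$ and $\mathfrak c^*=\mathfrak t_{-1}$.

The compact torus of $\mathfrak t$ and $\theta$ generate a compact group, so they preserve a compact real form. Let $u\mapsto\bar u$ be minus the conjugation of this form. It fixes the coroots and exchanges $\mathfrak g_j$ with $\mathfrak g_{-j}$. For the norm $\|u\|^2=(u,\bar u)$, the adjoint of $\operatorname{ad}u$ is $\operatorname{ad}\bar u$.

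### 2.2. The image of restriction

Put $\mathcal B=\mathbb C[\mathfrak c\oplus\mathfrak c^*]^W$, and let $\mathcal A\subset\mathcal B$ be the image of res. It is a bigraded subalgebra containing $\mathbb C[\mathfrak c]^W$, $\mathbb C[\mathfrak c^*]^W$ and the pairing $(x,y)$. It is closed under the Poisson bracket, because res is a Poisson map [BLLT, §3].

Substituting $y=\bar x$ identifies $\mathbb C[V\oplus V^*]^G$ with the polynomials in $x,\bar x$ invariant under the compact form of $G$. In particular $\mathcal A$ is stable under complex conjugation, which exchanges the two degrees.

Sections 2–6 prove that $\mathcal A=\mathcal B$.

### 2.3. Reductions

The assertion is compatible with direct sums. If $\theta$ cyclically permutes $k$ simple factors, projection to one factor identifies $\mathfrak g_0$ and $\mathfrak g_{\pm1}$ with the corresponding spaces for $(\theta^k,\zeta^k)$. So we may assume that $\mathfrak g$ is simple.

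The cases $m\le2$ are [Jo] and [Te], and $r=0$ is trivial. If $r=1$, then $\mathcal B$ is generated by $x^{|W|}$, $xy$ and $y^{|W|}$.

Since $\sigma$ is defined over $\mathbb Q$, we have $r\varphi(m)\le\operatorname{rk}\mathfrak g$, where $\varphi$ is Euler's function. Suppose $m\ge3$ and equality holds. The Galois conjugates of $\mathfrak c$ then span $\mathfrak t$, so $\mathfrak l=\mathfrak t$ and $\mathfrak l_0=0$. General points of $V$ have closed orbits and finite stabilizers, and [BLLT, Theorem 1.2] applies.

Through Section 6 we therefore assume
$$\mathfrak g\text{ simple},\qquad m\ge3,\qquad r\ge2,\qquad r\varphi(m)<\operatorname{rk}\mathfrak g.$$
Then either $\mathfrak g$ is classical of rank at least 5, or $\mathfrak g$ has type $E$ and $m\in\{3,4,6\}$.

### 2.4. Restricted roots

Put $\mathfrak a=\mathfrak c\oplus\mathfrak c^*\subset\mathfrak t$. The nonzero weights $\alpha$ of $\mathfrak a$ on $\mathfrak g$ are the *restricted roots*. Let $\mathfrak g^\alpha$ be the weight spaces and $n_\alpha$ their dimensions, so that $\mathfrak q=\bigoplus\mathfrak g^\alpha$.

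Since $\alpha(\bar x)=\overline{\alpha(x)}$, a restricted root is determined by its values on $\mathfrak c$. The group $\langle\theta\rangle$ permutes the $\mathfrak g^\alpha$ freely. The group $W$ acts orthogonally on $\mathfrak a$, commutes with $\sigma$, and preserves the restricted roots and their multiplicities.

**Lemma 3.** Let $H\subset\mathfrak c$ be the kernel of a restricted root $\alpha$, and let $W_H$ be its pointwise stabilizer.

(a) $W_H\ne1$.

(b) If $m=3$ and $3\nmid|W_H|$, then the centre of $\mathfrak g_0$ is orthogonal to $\mathfrak g^{\pm\alpha}$.

*Proof.* Decompose the centralizer of $H$ into its centre and minimal θ-stable semisimple ideals. By maximality, $\mathfrak c$ is the sum of its projections to these summands. So $\mathfrak c=H\oplus\mathbb Cu$, where $\mathbb Cu$ is a Cartan subspace for one such ideal $\mathfrak s$. This ideal contains $\mathfrak g^{\pm\alpha}$, and the Weyl group of $\mathfrak s_1$ embeds in $W_H$.

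If that Weyl group were trivial, $\mathfrak s_1$ would have a nonzero invariant linear form, hence a nonzero fixed vector. A fixed vector is semisimple, so it is conjugate to a multiple of $u$. Thus $[\mathfrak s_0,u]=0$. But for $0\ne v\in\mathfrak g^\alpha$, the element $\sum_j\theta^jv\in\mathfrak s_0$ does not commute with $u$. This proves (a).

In (b), $\theta|_{\mathfrak s}$ is not inner. Otherwise it would lie in a torus that it fixes, and would give an element of order 3 in $W_H$. So it permutes three simple factors, or is an outer automorphism of $D_4$ of order 3. In both cases $\mathfrak s_0$ is simple. The orthogonal projection to $\mathfrak s$ of a central element of $\mathfrak g_0$ is central in $\mathfrak s_0$, hence zero. ∎

We will also use Weyl's theorem [We] that multisymmetric functions are generated by power sums, in this form:
$$\mathbb C[x,y]^{G(e,1,r)}\text{ is generated by the }\sum_{i=1}^r x_i^ay_i^b\text{ with }a\equiv b\pmod e.\tag{3}$$

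## 3. Classical types

Let $U$ be the standard module. There are three possibilities.

(i) $\mathfrak g=\mathfrak{sl}(U)$ and $\theta=\operatorname{Ad}g$.

(ii) $\mathfrak g=\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$, and $\theta=\operatorname{Ad}g$ for an isometry $g$ of the defining form $\beta$.

(iii) $\mathfrak g=\mathfrak{sl}(U)$ and $\theta(X)=-X^\dagger$, where $\dagger$ is the adjoint for a nondegenerate bilinear form $\beta$. Define $g$ by $\beta(v,u)=\beta(u,gv)$. Then $g$ is an isometry and $\theta^2=\operatorname{Ad}g$.

Define $e$ by $\mu_e=\langle\zeta\rangle$, $\langle\zeta,-1\rangle$ or $\langle-\zeta\rangle$, respectively.

**Coordinates.** Diagonalize $\mathfrak t$ on $U$. Then $\sigma$ permutes the diagonal entries, with an overall minus sign in (iii). Its $\zeta$-eigenvectors are automatically traceless, as $\zeta\ne\pm1$. So $\mathfrak c$ has a basis $c_1,\dots,c_r$ of diagonal matrices with disjoint supports, where the nonzero entries of $c_i$ run through $\mu_e$ with constant multiplicity $d_i$. Write $x=\sum x_ic_i$ and $y=\sum y_i\bar c_i$.

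The group $W$ permutes the weights of $\mathfrak c$ on $U$, so $W\subset G(e,1,r)$. Each $x_i-\eta x_j$ with $i\ne j$ and $\eta\in\mu_e$ is a restricted root. Lemma 3 gives $W\supset G(e,e,r)$. Hence $W=G(e,p,r)$ for some $p\mid e$, and all the $d_i$ are equal.

For $a\equiv b\pmod e$, the invariant $\operatorname{tr}(x^ay^b)$ restricts to a nonzero multiple of $\sum x_i^ay_i^b$. By (3),
$$\mathcal A\supset\mathbb C[x,y]^{G(e,1,r)}.\tag{4}$$
This settles the case $p=1$.

**Claim.** The algebra $\mathbb C[V]^G$ is spanned by functions $\Theta(x^{k_1},\dots,x^{k_s})$, where $\Theta$ is a $G$-invariant multilinear form on $\operatorname{End}U$, each $k_j>0$, and $e\mid2k_j$.

*Proof.* Let $U_\lambda$ be the eigenspaces of $g$. In (i), $G$ is the image of $\prod GL(U_\lambda)$. In (ii) and (iii), $\beta$ pairs $U_\lambda$ with $U_{1/\lambda}$. Then $G$ is the image of a product of general linear groups and of the special orthogonal or symplectic groups of $U_{\pm1}$. In (iii), $U_1$ is orthogonal and $U_{-1}$ is symplectic. An element $x\in V$ maps $U_\lambda$ to $U_{\zeta\lambda}$ in (i) and (ii), and to $U_{\zeta^2\lambda}$ in (iii).

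By the first fundamental theorems for $GL$, $Sp$ and $SO$ [We], the invariants are spanned by complete contractions of copies of the blocks of $x$. The contractions use the pairings and the volume forms of the orthogonal eigenspaces. Each copy of $x$ has two indices. So the copies form chains, each of which is closed or has both ends at volume forms.

In (ii) and (iii), $x^\dagger$ is a fixed scalar multiple of $x$. Hence in all cases a chain of length $k$ is a scalar multiple of a block of $x^k$. A closed chain joins an eigenspace to itself, and an open chain joins orthogonal eigenspaces. Either way it vanishes unless $\zeta^{2k}=1$, and this implies $e\mid2k$. ∎

On $\mathfrak c$ we have $x^k=\sum x_i^kc_i^k$. Applying the Claim to the invariant $(x_1\cdots x_r)^{e/p}$ shows that $p\le2$.

Let $p=2$ and $k=e/2$. The monomial $(x_1\cdots x_r)^k$ occurs in the restriction of some function from the Claim. Necessarily $s=r$ and all $k_j=k$. Put $F(X)=\Theta(X,\dots,X)$. By $W$-invariance,
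$$F\Big(\sum t_ic_i^k\Big)=c\,t_1\cdots t_r+F_0(t_1^2,\dots,t_r^2),$$
with $c\neq0$ and $F_0$ symmetric.

Let $N$ be the span of the monomials $X^aY^b$ with $a-b\equiv k\pmod e$. For $n\in N$, the function $F(n(x,y))$ is an invariant on $V\oplus V^*$. On $\mathf\mathfrak c\oplus\mathfrak c^*$ we have $n(x,y)=\sum n(x_i,y_i)c_i^k$. By (4), $\prod_i n(x_i,y_i)\in\mathcal A$. These products span $(N^{\otimes r})^{S_r}$, and
$$\mathcal B=\mathbb C[x,y]^{G(e,1,r)}\oplus(N^{\otimes r})^{S_r}.$$
Thus $\mathcal A=\mathcal B$ in the classical types.

## 4. Type $E$: three cases

Now let $\mathfrak g$ have type $E$, with $m\in\{3,4,6\}$. Rescale the form so that roots have squared length 2. Regard $E_6\subset E_7\subset E_8$ as the orthogonal complements of subsystems $A_2\supset A_1\supset\emptyset$ in $E_8$.

We use Springer's theorem [Sp, Theorem 3.4]. In a Weyl group with degrees $d_i$, the maximal $\eta$-eigenspaces of elements are all conjugate, and have dimension $\#\{i:\eta^{d_i}=1\}$.

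**Lemma 4.** The space $\mathfrak a$ is the orthogonal complement of a parabolic subsystem $\Psi$ of $E_8$, and one of the following holds.

| Case | $\Psi$ | Roots in $\mathfrak a$ | $r$ | Conditions |
|---|---|---|---|---|
| I | $D_4$ | $D_4$ | 2 | |
| II | $2A_2$ | $2A_2$ | 2 | $m=3,6$ |
| III | $A_2$ | $E_6$ | 3 | $m=3,6$; type $E_7$ or $E_8$ |

*Proof.* Apply Springer's theorem to $(\sigma,\zeta)$, or to $(-\sigma,-\zeta)$ if $\theta$ is outer. It gives $\mathfrak c\subset\mathfrak c_{\max}=\ker(\sigma_0-\zeta)$, where $\sigma_0\in\sigma W(\Delta)$ can be taken as follows.

1. For inner $E_6$ with $m=4,6$, and for outer $E_6$ or $E_7$ with $m=4$, we have $\dim\mathfrak c_{\max}=2$. The stabilizer of a $D_4$ in $W(E_6)$ induces $W(F_4)$ on its span, and this group already realizes such eigenspaces. We are in Case I.
2. In the other $E_6$ and $E_7$ cases, $\dim\mathfrak c_{\max}=3$. Here $\pm\sigma_0\in W(E_6)$ has order 3 and fixes no nonzero vector in the span of $E_6$.
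3. For $E_8$, $\dim\mathfrak c_{\max}=4$, and $\sigma_0$ has only the eigenvalues $\zeta^{\pm1}$.

The element $\sigma_0^{-1}\sigma$ fixes $\mathfrak c$ pointwise. So it lies in the Weyl group of $\mathfrak l$, and fixes $\mathfrak z$. Consequently $\mathfrak c=\mathfrak c_{\max}\cap\mathfrak z$.

In item 2, extend $\sigma_0|_{E_6}$ over the orthogonal $A_2$ to an element of $W(E_8)$ with eigenvalues $\zeta^{\pm1}$. In items 2 and 3, let $\Psi$ be the set of roots of $E_8$ vanishing on $\mathfrak c$. Then $\Psi^\perp$ is the sum of two conjugate eigenspaces. The equality $\mathfrak c=\mathfrak c_{\max}\cap\mathfrak z$ shows that these are $\mathfrak c$ and $\mathfrak c^*$.

So $\Psi$ has rank 2 or 4 and has an automorphism with eigenvalues $\zeta^{\pm1}$. For $m=3,6$ this leaves $A_2$, $2A_2$ and $D_4$. For $m=4$ it leaves $D_4$, together with $2A_1$, $4A_1$ and $2A_2$ with the components exchanged in pairs.

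To exclude the last three, let $\mathfrak s,\theta\mathfrak s$ be an exchanged pair of simple factors of $\mathfrak l'$. The degree 1 part of their sum is isomorphic to the $(-1)$-eigenspace of $\theta^2$ on $\mathfrak s$. This consists of nilpotent elements only if $\theta^2|_{\mathfrak s}=1$. Then $\mathfrak a$ is a Cartan subspace for the involution $\theta^2$ of $E_8$, with centralizer $\mathfrak l$. But for the two symmetric pairs of type $E_8$, this centralizer has derived algebra $0$ or $D_4$. ∎

For $r=2$ we use orthogonal coordinates $x_1,x_2$ of equal norm on $\mathfrak c$, with conjugate coordinates $y_1,y_2$ on $\mathfrak c^*$. Put
$$z_i=x_iy_i,\qquad h_j=z_1^j+z_2^j,\qquad P_k=x_1^ky_2^k+x_2^ky_1^k.$$
Then $h_1\in\mathcal A$. The next lemma is in the spirit of Wallach's Poisson generation argument [Wa].

**Lemma 5.** Let $W=G(e,p,2)$ with $p\le2$. Suppose that $h_2\in\mathcal A$ and, if $p=2$, that $P_{e/2}\in\mathcal A$. Then $\mathcal A=\mathcal B$.

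*Proof.* For $\lambda\in\mathbb Z^2$, let $M_\lambda$ be the monomial whose $i$-th factor is $x_i^{\lambda_i}$ if $\lambda_i\ge0$, and $y_i^{-\lambda_i}$ otherwise. Write $[f]$ for the sum of $f$ and its image under $1\leftrightarrow2$. Then $\mathcal B$ is the sum of the spaces $\mathcal B_\lambda=[M_\lambda\mathbb C[z_1,z_2]]$, where $\lambda_1\equiv\lambda_2\pmod e$ and $e/p$ divides $\lambda_1$.

Bracketing with $h_2$ multiplies the polynomial in $z$ by $\pm2(\lambda_1z_1+\lambda_2z_2)$. If $\lambda_1\ne\lambda_2$, this linear form and $h_1$ generate $\mathbb C[z_1,z_2]$. If $\lambda_1=\lambda_2$, then $\mathcal B_\lambda=M_\lambda\mathbb C[h_1,h_2]$. In both cases $[M_\lambda]\in\mathcal A$ implies $\mathcal B_\lambda\subset\mathcal A$.

Induct on $|\lambda_1|+|\lambda_2|$. If $\lambda_1\lambda_2\ge0$, then $[M_\lambda]$ lies in $\mathbb C[\mathfrak c]^W$ or $\mathbb C[\mathfrak c^*]^W$. Otherwise we may take $\lambda=(a,-b)$ with $a,b>0$. If $a\ge e$, then
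$$[x_1^ay_2^b]=(x_1^e+x_2^e)[x_1^{a-e}y_2^b]-[x_1^{a-e}x_2^ey_2^b],$$
and induction applies to both brackets on the right. The case $b\ge e$ is symmetric. The only remaining element is $P_{e/2}$. ∎

## 5. Case I

The restricted roots form a system of type $F_4$. Its 24 long roots have multiplicity 1. Its 24 short roots have squared length 1, and multiplicity $2,4,8$ for $E_6,E_7,E_8$.

By Springer's theorem, $\sigma|_{\mathfrak a}$ is unique up to conjugacy in $W(F_4)$. So we may choose coordinates in which the short roots are
$$\alpha(x)=ux_1+vx_2,\qquad\alpha(y)=\bar uy_1+\bar vy_2,$$
where $(u,v)$ runs through the following $\zeta$-stable 24-cell:

- for $m=4$: $(\mu_4,0)$, $(0,\mu_4)$, and $\big(\frac{\pm1\pm i}2,\frac{\pm1\pm i}2\big)$;
- for $m=3,6$: $(\mu_6,0)$ and $\pm(\omega^ju_0,\omega^kv_0)$, where $u_0=i/\sqrt3$ and $v_0=\sqrt{2/3}$.

The centralizer of $\sigma$ in $W(F_4)$ contains $W$. It is the following Shephard–Todd group [Sp]:

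- for $m=4$: $G_8$, with degrees $8,12$ and six mirrors of order 4;
- for $m=3,6$: $G_5$, with degrees $6,12$ and eight mirrors of order 3.

The restricted roots have six distinct kernels in the first case. In the second they have eight, four from each root length. By Lemma 3, every mirror of the centralizer is a mirror of $W$.

Thus $W=G_5$ for $m=3,6$. For $m=4$, $W$ contains the normal subgroup $G(4,2,2)$ of $G_8$, whose quotient is $S_3$. Up to conjugacy, $W$ is then $G(4,2,2)$, $G(4,1,2)$ or $G_8$.

### 5.1. The groups $G(4,p,2)$

Let $f\in\mathbb C[V]^G$, and let $x\in\mathfrak c$ be general. By equivariance, the Hessian $V\to V^*$ of $f$ at $x$ sends $[\xi,x]$ to $[\xi,df_x]$ for $\xi\in\mathfrak g_0$. So on $\mathfrak q_1$ it agrees with the operator that acts on $\mathfrak g^\alpha$ by $\alpha(df_x)/\alpha(x)$.

Being symmetric, the Hessian maps $\mathfrak l_1$ to $\mathfrak l_{-1}$, and there it is determined by (2). Its Hilbert–Schmidt norm therefore satisfies
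$$\|\operatorname{Hess}_xf\|^2=\|\operatorname{Hess}_x(f|_{\mathfrak c})\|^2+\frac1m\sum_\alpha n_\alpha\left|\frac{\alpha(df_x)}{\alpha(x)}\right|^2.$$
By §2.2 this function belongs to $\mathcal A$.

Take $f|_{\mathfrak c}=(x_1^4+x_2^4)/4$. For the mirror $x_i=0$, the squared ratio is $|x_i|^4$. For the mirror $x_1=\eta x_2$ with $\eta\in\mu_4$, it is $|x_1^2+\eta x_1x_2+\eta^2x_2^2|^2$. Each mirror carries four long and four short roots, so all six have the same weight $c>0$. We obtain
$$9h_2+c(5h_2+4z_1z_2)=(9+3c)h_2+2c\,h_1^2\in\mathcal A.$$
Hence $h_2\in\mathcal A$.

If $p=2$, repeat the argument in the coordinates $(x_1\pm x_2)/\sqrt2$, in which $W$ and the mirrors have the same form. This gives $h_1^2+2z_1z_2+P_2\in\mathcal A$, so $P_2\in\mathcal A$. Lemma 5 now applies.

### 5.2. Separating the short roots

From here on, $W$ is $G_5$ or $G_8$. Both groups are transitive on the short roots.

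**Lemma 6.** For $a+b>0$, the sum $S_{a,b}=\sum_{\alpha\text{ short}}\alpha(x)^a\alpha(y)^b$ lies in $\mathcal A$.

*Proof.* Put $\Omega_j=\sum_k\operatorname{ad}(e_k)\operatorname{ad}(e^k)$, where $e_k$ and $e^k$ are dual bases of $\mathfrak g_j$ and $\mathfrak g_{-j}$. The operator $\Omega=\Omega_1-\Omega_0$ commutes with $G$. Let $\Pi_\alpha$ be the projection onto $\mathfrak g^\alpha$, and put $\nu_\alpha=\operatorname{tr}(\Pi_\alpha\Omega)$. The invariant $\operatorname{tr}\big((1-\Omega)(\operatorname{ad}x)^a(\operatorname{ad}y)^b\big)$ restricts to
$$\sum_\alpha(n_\alpha-\nu_\alpha)\,\alpha(x)^a\alpha(y)^b.$$
The coefficients are $W$-invariant. It suffices to show that they vanish on long roots and are positive on short roots.

Define $T_\alpha\in\operatorname{End}\mathfrak g$ by $(T_\alpha X,Y)=\operatorname{tr}(\Pi_\alpha\operatorname{ad}X\operatorname{ad}Y)$. It preserves $\mathfrak l$ and each $\mathfrak g^\beta$. If $\pi_j$ is the projection onto $\mathfrak g_j$, then $\nu_\alpha=\operatorname{tr}\big(T_\alpha(\pi_1-\pi_0)\big)$.

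Now $\pi_1-\pi_0$ is a linear combination of $\theta,\dots,\theta^{m-1}$, and each of these moves every $\mathfrak g^\beta$. So only $\mathfrak l$ contributes to the trace. On $\mathfrak l$, the form $(T_\alpha X,Y)$ is the trace form of the $\mathfrak l$-module $\mathfrak g^\alpha$. There are three kinds of contribution.

- The space $\mathfrak z_1=\mathfrak c$ contributes $n_\alpha|\alpha|^2/2$.
- The space $\mathfrak z_0$ is defined over $\mathbb R$, so it contributes minus a sum of squares of real numbers.
- Let $\mathfrak s$ be a minimal θ-stable ideal of $\mathfrak l'$. On each simple factor, $T_\alpha$ is a nonnegative scalar. The contribution of $\mathfrak s$ is the mean of these scalars times $\dim\mathfrak s_1-\dim\mathfrak s_0$. This is at most $0$ by (1).

So $\nu_\alpha\le n_\alpha/2$ for short $\alpha$. For long $\alpha$, the line $\mathfrak g^\alpha$ is killed by $\mathfrak z_0\oplus\mathfrak l'$, so $\nu_\alpha=1=n_\alpha$. ∎

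### 5.3. Generation for $G_5$ and $G_8$

Substituting $y=(x_2,-x_1)$ sends $f\in\mathcal B$ of bidegree $(a,b)$ to a binary form $\hat f$. This form lies in
$$L_{a,b}=\{\phi\text{ of degree }a+b:\ \phi\circ w=\det(w)^b\phi\text{ for all }w\in W\}.$$
We have $\hat f=0$ exactly when $h_1$ divides $f$. By induction on degree, it suffices to show that $\mathcal A_{a,b}\to L_{a,b}$ is onto for all $a,b$.

Let $\ell$ be the common order of the mirrors, and let $J$ be the product of their linear forms. Thus $(\ell,\deg J)$ is $(4,6)$ or $(3,8)$. Let $f_1,f_2$ be the basic invariants, in order of degree. If $b\equiv j\pmod\ell$ and $0\le j<\ell$, every element of $L_{a,b}$ is divisible by $J^j$. So $L_{a,b}$ is spanned by monomials $J^jf_1^sf_2^t$.

Since $\deg J\equiv2$ and $\deg f_i\equiv0\pmod\ell$, such a monomial forces $a\equiv j\pmod \ell$. Hence $j\le b\le a+b-j$. So $b$ can be distributed among the factors of the monomial as follows: each $J$ receives a number in $\{1,1+\ell,\dots,\deg J-1\}$, and each $f_i$ receives a number in $\{0,\ell,\dots,\deg f_i\}$.

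It therefore suffices to treat the bidegrees of these single factors. By complex conjugation we may assume $a\ge b$, and the case $b=0$ is Vinberg's theorem.

For $b\ge1$, the coefficients of $x_1^{a+b}$, $x_2^{a+b}$ and $x_1^{a+b-1}x_2$ in $\hat S_{a,b}$ are
$$C=(-1)^b\sum u^a\bar v^b,\qquad C'=\sum v^a\bar u^b,\qquad C''=(-1)^{b-1}\sum u^{a-1}\bar v^{b-1}(b|u|^2-a|v|^2).$$
Summing over the 24 vectors gives the following values.

| $W$ | $(a,b)$ | Basis of $L_{a,b}$ | Coefficients |
|---|---|---|---|
| $G_8$ | $(5,1)$ | $J$ | $C''=12$ |
| $G_8$ | $(4,4)$ | $f_1$ | $C=1$ |
| $G_8$ | $(8,4)$ | $f_2$ | $C=-1/4$ |
| $G_5$ | $(3,3)$ | $f_1$ | $C=C'=-18u_0^3v_0^3$ |
| $G_5$ | $(7,1)$ | $J$ | $C''=80/9$ |
| $G_5$ | $(4,4)$ | $J$ | $C''=24u_0^3v_0^3$ |
| $G_5$ | $(9,3)$ | $f_1^2,\ f_2$ | $C/C'=-1/8$ |

The first six rows give surjectivity directly. In the last row, $f_1^2$ is already in the image, as a product. It has equal extreme coefficients by the fourth row, so $\hat S_{9,3}$ is independent of it.

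Only the bidegree $(6,6)$ for $G_5$ remains. Again we need an element of the image independent of $f_1^2$. On polynomials in the $x_iy_j$, the substitution takes the Poisson bracket to a nonzero multiple of the Jacobian of binary forms. Indeed, it suffices to check this on the $x_iy_j$ themselves, where the substitution is the projection $\mathfrak{gl}_2\to\mathfrak{sl}_2$.

So $\{S_{3,3},S_{4,4}\}\in\mathcal A_{6,6}$ maps to a nonzero multiple of $\operatorname{Jac}(f_1,J)$. The group $G_5$ acts on $\mathbb P^1$ as the tetrahedral group. The zeros of $f_1$ form its orbit of size 6, and those of $J$ form its two orbits of size 4. At a zero of $f_1$ we thus have $df_1\ne0$ and $J\ne0$. By Euler's identity the Jacobian is nonzero there, so it is not a multiple of $f_1^2$. This completes Case I.

## 6. Cases II and III

In these cases $\mathfrak l'$ is a sum of at most two copies of $\mathfrak{sl}_3$, and $\dim\mathfrak z/\mathfrak a\le1$.

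**Lemma 7.** If $m=6$, then $\theta$ acts on each simple factor of $\mathfrak l'$ as an outer involution. The grading given by $(\theta^2,\zeta^2)$ has the same $\mathfrak c$ and $\mathfrak c^*$, and its algebra $\mathcal A$ is contained in that of $\theta$.

*Proof.* In the proof of Lemma 4, $-\sigma_0$ has order 3, and $\sigma_0^{-1}\sigma$ lies in the Weyl group of $\mathfrak l$. So $\theta$ preserves each factor and is outer on it.

An outer automorphism of $\mathfrak{sl}_3$ of order dividing 6 has eigenvalues $1,t^{\pm1},-1,-t^{\pm1},-t^{\pm2}$, with $t^6=1$. If $t\ne\pm1$, the eigenvalue $\zeta$ occurs twice and $1$ occurs once, contradicting (1). Thus $\theta^2$ is trivial on $\mathfrak l/\mathfrak a$, and its $\zeta^{\pm2}$-eigenspaces in $\mathfrak l$ are $\mathfrak c$ and $\mathfrak c^*$. Finally, invariants for $\theta^2$ restrict to invariants for $\theta$. ∎

For $m=3$ we use the following observation.

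(∗) *If $\theta$ acts on a factor of $\mathfrak l'$ as $\operatorname{Ad}t$, with $t\in SL_3$ and $t^3=1$, then $t$ is scalar.*

Otherwise $t$ has eigenvalues $1,\omega,\omega^2$. The factor then has dimension 3 in degree 1 and dimension 2 in degree 0, contradicting (1).

### 6.1. Case II

Under $4A_2$, the algebra $\mathfrak e_8$ is the sum of $\mathfrak{sl}_3^4$ and eight modules of dimension 27. Each is a tensor product of three standard or dual modules, in the pattern of a nonzero word of the tetracode. Let the first two copies of $A_2$ span $\mathfrak a$. Both are $\sigma$-stable.

Choose coordinates in which their minuscule weights are $\pm\omega^jx_1$ and $\pm\omega^jx_2$. After a possible change of sign, the restricted roots are:

- multiples of $x_1$ and of $x_2$, including all the longest ones, $\pm\sqrt{-3}\,\omega^jx_i$;
- $\pm(\omega^jx_1-\omega^kx_2)$, with multiplicity 3;
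- $\pm(\omega^jx_1+\omega^kx_2)$, with multiplicity $n=0,1,3$ for $E_6,E_7,E_8$.

Since $W$ preserves the longest ones, $W\subset G(6,1,2)$. Lemma 3 gives $W\supset G(3,3,2)$. Moreover $\theta$ is a diagram automorphism of order at most 2 times an element of a torus fixed by it. So $\theta^2\in G$, and $W$ contains the scalar $\zeta^2$. Hence $W$ is $G(3,1,2)$, $G(6,2,2)$ or $G(6,1,2)$.

**Step 1: if $m=3$, then $\theta$ is trivial on $\mathfrak l'$.** The first two copies of $\mathfrak{sl}_3$ and any simple factor of $\mathfrak l'$ lie in a θ-stable subalgebra of type $E_6$. On it, $\theta=\operatorname{Ad}(t_1,t_2,t_3)$ with $t_i\in SL_3$.

For $i=1,2$, the element $t_i$ represents a Coxeter element, so $t_i^3=1$. Since $\theta^3=1$ on the 27-dimensional summands, also $t_3^3=1$. Now apply (∗).

**Step 2: $h_2\in\mathcal A$.** By Lemma 7 we may assume $m=3$. By Step 1,
$$\dim\mathfrak g_0=\dim\mathfrak l-4+\tfrac13\dim\mathfrak q=30,\ 49,\ 92$$
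for $E_6,E_7,E_8$. The semisimple fixed algebras of automorphisms of order 3 are $3A_2$ in $E_6$, $A_2A_5$ in $E_7$, and $A_8$ or $A_2E_6$ in $E_8$. Their dimensions are $24,43,80,86$. So $\mathfrak g_0$ is not semisimple, and at least two Kac coordinates of $\theta$ are nonzero.

The lowest weights of $V$ are the affine simple roots with Kac coordinate 1. Each is linearly independent of the roots with coordinate 0, so it is nonzero on the centre of $\mathfrak g_0$. Thus a general central element $\xi$ acts invertibly on $V$.

Let $\xi_\alpha$ be the component of $\xi$ in $\mathfrak g^\alpha$. Then $\mathcal A$ contains the nonzero function
$$\|(\operatorname{ad}x)^2\xi\|^2=\sum_\alpha\|\xi_\alpha\|^2|\alpha(x)|^4.$$
The mirrors other than the coordinate axes have order 2. By Lemma 3(b), only multiples of $x_1$ and $x_2$ contribute. By $W$-invariance, the function is a nonzero multiple of $h_2$.

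**Step 3: $E_6$ and $E_7$.** The invariant $\operatorname{tr}\big((\operatorname{ad}x)^3(\operatorname{ad}y)^3\big)$ restricts to $18(n-3)P_3$ plus a symmetric polynomial in $z_1,z_2$. Since $n\ne3$, we get $P_3\in\mathcal A$. Lemma 5 applies.

**Step 4: $E_8$.** By Lemma 5 it suffices to show that $\operatorname{diag}(-1,1)\in W$.

The first $A_2$ lies in a $D_4$ orthogonal to the second $A_2$. The longest element of this $D_4$ is represented by an element $g\in E_8$ that acts on $\mathfrak c$ as $\operatorname{diag}(-1,1)$. Then $\theta'=g\theta g^{-1}$ agrees with $\theta$ on $\mathfrak a$.

On the factors of $\mathfrak l'$, both automorphisms are trivial if $m=3$, and both are outer involutions if $m=6$. All outer involutions of $\mathfrak{sl}_3$ are conjugate under inner automorphisms. So, after multiplying $g$ by an element of the Levi subgroup with Lie algebra $\mathfrak l$, we may assume that $\theta'\theta^{-1}$ centralizes $\mathfrak l$.

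Since $E_8$ is adjoint, the centre of this Levi subgroup is the connected torus $\exp\mathfrak a$. Thus $\theta'\theta^{-1}\in\exp\mathfrak a$. As $1-\sigma$ is invertible on $\mathfrak a$, multiplying $g$ by an element of this torus gives $\theta'=\theta$. Since $E_8$ is simply connected, Steinberg's theorem gives $g\in G$. This completes Case II.

### 6.2. Case III

Let $\mathfrak e\subset\mathfrak g$ be the θ-stable subalgebra of type $E_6$ with Cartan subalgebra $\mathfrak a$. Then
$$\mathfrak g=\mathfrak e\oplus\mathfrak f\oplus(\mathbf{27}\otimes F)\oplus(\mathbf{27}\otimes F)^*.$$
For $E_7$, $\dim F=1$ and $\mathfrak f=\mathfrak{gl}(F)$. For $E_8$, $\dim F=3$ and $\mathfrak f=\mathfrak{sl}(F)$.

The centralizer of $\sigma$ in the automorphism group of the root system $E_6$ is $G_{25}\times\{\pm1\}=G_{26}$ [Sp]. It has 12 conjugate mirrors of order 3 and 9 mirrors of order 2. These are the kernels of the 72 roots and of the 54 minuscule weights. Lemma 3 gives $W=G_{26}$, both for $m=3$ and for $m=6$. By Lemma 7 we may assume $m=3$.

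**An ideal of $\mathfrak g_0$.** Let $O$ run over the 24 $\sigma$-orbits of roots of $\mathfrak e$. For a root vector $e_\alpha$ with $\alpha\in O$, put $b_O=e_\alpha+\theta e_\alpha+\theta^2e_\alpha$. These vectors form a basis of $\mathfrak e_0$.

The fixed algebras of automorphisms of order 3 of $E_6$ have dimensions $24,28,30,36,46$, and the first is $\mathfrak{sl}_3^3$. So $\mathfrak e_0=\mathfrak{sl}_3^3$. Hence $\theta|_{\mathfrak e}=\operatorname{Ad}s$, where $s$ has order 3 in the simply connected group $E$ of $\mathfrak e$. On $\mathbf{27}$, the element $s$ has three eigenspaces of dimension 9. Each is annihilated by a different one of the three factors of $\mathfrak e_0$.

On $\mathbf{27}\otimes F$, the automorphism $\theta$ acts as $s\otimes t$ with $t^3=1$, and $t\in SL(F)$ in type $E_8$. By (∗), $t$ is scalar. So the fixed part of $\mathbf{27}\otimes F$ involves just one eigenspace of $s$. The factor $\mathfrak s\cong\mathfrak{sl}_3$ annihilating that eigenspace is an ideal of $\mathfrak g_0$. The orthogonal projection $\Pi:\mathfrak g\to\mathfrak s$ therefore commutes with $G$.

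**The matrix of $\Pi$.** Let $T\subset E$ be the torus with Lie algebra $\mathfrak a$, and let $\Lambda$ be its character lattice. Since $1-\sigma$ is invertible, there is $\tau\in T$ such that $\theta(\tau)\tau^{-1}$ is a nontrivial central element of $E$. Then $\tau$ cyclically permutes the three eigenspaces of $s$ in $\mathbf{27}$, and hence the three factors of $\mathfrak e_0$. So on $\mathfrak e_0$,
$$\Pi+\tau\Pi\tau^{-1}+\tau^2\Pi\tau^{-2}=1.$$
Since $\tau$ is diagonal in the basis $b_O$, every diagonal entry of $\Pi$ equals $1/3$.

The group $T^\theta$ lies in the connected group $E^\theta$, so it commutes with $\Pi$ on $\mathfrak e_0$. It acts on $b_O$ through the class of $O$ in $\Lambda/(1-\sigma)\Lambda$.

To find these classes, use the Eisenstein model of $E_6$, in which $\sigma$ is multiplication by $\omega$. The roots are $\pm\sqrt{-3}\,\omega^j\varepsilon_i$ and $\pm(\omega^a,\omega^b,\omega^c)$, and
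$$\Lambda=\{v\in\mathbb Z[\omega]^3:\ v_1+v_2+v_3\equiv0\bmod\sqrt{-3}\}.$$
The roots congruent to $\sqrt{-3}\,\varepsilon_1$ modulo $(1-\omega)\Lambda$ are exactly the nine roots $\sqrt{-3}\,\omega^j\varepsilon_i$. Call this class $\mathcal C_0$. Since $W$ is transitive on the roots, there are eight classes, permuted transitively by $W$. Each consists of three orbits.

For each class $\mathcal C$, the projection $\Pi$ preserves the span of the three $b_O$ with $O\subset\mathcal C$. There it has trace 1, hence rank 1. On this span, every diagonal operator $X$ therefore satisfies $\Pi X\Pi=\frac13\operatorname{tr}(X)\,\Pi$.

**The invariants.** Let $x\in\mathfrak c$, $y\in\mathfrak c^*$ and $a\equiv b\pmod3$. Then $(\operatorname{ad}x)^a(\operatorname{ad}y)^b$ multiplies $b_O$ by $\alpha_O(x)^a\alpha_O(y)^b$, for any $\alpha_O\in O$. Hence, if $a_k\equiv b_k\pmod 3$ for all $k$, the $G$-invariant function
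$$\operatorname{tr}\prod_{k=1}^d\Big(\Pi\,(\operatorname{ad}x)^{a_k}(\operatorname{ad}y)^{b_k}\Big)$$
restricts to
$$3^{-d}\sum_{\mathcal C}\ \prod_{k=1}^d\ \sum_{O\subset\mathcal C}\alpha_O(x)^{a_k}\alpha_O(y)^{b_k}.$$
This is a nonzero multiple of the $W$-average of the term with $\mathcal C=\mathcal C_0$.

Take the roots $\sqrt{-3}\,\varepsilon_i$ as coordinates on $\mathfrak c$. By (3), the terms with $\mathcal C=\mathcal C_0$ span the invariants of $G(3,1,3)$. This group preserves the roots and commutes with $\sigma$, so it lies in $W$. Averaging its invariants over $W$ therefore gives all of $\mathcal B$.

This proves that $\mathcal A=\mathcal B$ in every case.

## 7. Proofs of the theorems

### Theorem 2

Surjectivity has been proved. Since $\mathfrak c\oplus\mathfrak c^*\subset\mu^{-1}(0)$, it remains to show that every closed orbit in $\mu^{-1}(0)$ meets $\mathfrak c\oplus\mathfrak c^*$. We use the standard Kempf–Ness argument.

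Choose $(x,y)$ of minimal norm in the orbit. Then $[x,\bar x]+[y,\bar y]=0$. Since $[x,y]=0$, the Jacobi identity gives $([x,\bar x],[y,\bar y])=\|[\bar x,y]\|^2$. Therefore
$$\|[x,\bar x]\|^2+\|[y,\bar y]\|^2+2\|[\bar x,y]\|^2=0.$$
So $x$ and $\bar y$ are commuting semisimple elements of $V$, and some $g\in G$ carries both into $\mathfrak c$. As $\operatorname{ad}y$ is a normal operator, $y$ and $\bar y$ have the same centralizer. Thus $gy$ centralizes $\mathfrak l$, and $gy\in\mathfrak z_{-1}=\mathfrak c^*$. ∎

### Theorem 1

**(1)** Let $P\in D(V)^G$ have order at most $k$. Any $k+1$ successive commutators with invariant functions kill $P$, so they kill $\varrho(P)$. The differentials of $W$-invariant polynomials span each cotangent space of $\mathfrak c^{\rm reg}$. Hence $\varrho(P)$ has order at most $k$.

For an invariant function $f$, the $k$-fold commutator of $P$ with $f$ is the invariant function $k!\,\operatorname{symb}_k(P)(x,df_x)$. Applying $\varrho$ and using (2) gives
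$$\operatorname{symb}_k\varrho(P)=\operatorname{res}(\operatorname{symb}_kP).$$
By Theorem 2 and reductivity of $G$, every element of $\mathcal B$ of degree $k$ in $y$ is the symbol of such a $\varrho(P)$.

Conversely, let $F\in\mathbb C[\mathfrak c^{\rm reg}\times\mathfrak c^*]^W$ be the principal symbol of an element of $R$. Each homogeneous $g\in\mathbb C[\mathfrak c^*]^W$ comes from an invariant operator with constant coefficients, and such an operator is locally ad-nilpotent on $D(V)$. Applying $\varrho$ and taking symbols shows that some power of $\{g,\cdot\}$ kills $F$.

Up to sign, $\{g,\cdot\}$ differentiates in $x$ along the vector $dg_y\in\mathfrak c$. Suppose $F$ has a pole along a mirror. Choose $g$ so that $dg_y$ is transverse to that mirror for general $y$. Each application of $\{g,\cdot\}$ then raises the order of the pole by one, a contradiction.

So $F\in\mathcal B$, and $\operatorname{gr}R=\mathcal B$. Induction on order gives preimages of the same order.

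**(2)** The PBW theorem [EG] gives $\operatorname{gr}H^{\rm sph}_\kappa=\mathcal B$. By part (1), an inclusion $R\subset H^{\rm sph}_\kappa$ is an equality. For $\mathrm{rad}_\varsigma$, the inclusion is [BLNS, Theorem 1.1].

**(3)** Let $\mathsf{eu}\in R$ be the image of the Euler vector field. Then $R=\bigoplus_{j\in\mathbb Z} R_j$, where $\operatorname{ad}\mathsf{eu}$ acts on $R_j$ by $j$. Give filtration degree $j+2k$ to the elements of $R_j$ of order $k$. By part (1), this makes $R$ a filtered quantization of the Poisson algebra $\mathcal B$, graded by total degree.

Losev [Lo] proved that every filtered quantization of a symplectic quotient singularity is isomorphic, as a quantization, to a spherical symplectic reflection algebra. So for some $\kappa$ there is a filtered isomorphism $\phi:H^{\rm sph}_\kappa\to R$ inducing the identity on $\mathcal B$.

Since $\mathfrak g$ is semisimple, $\mathfrak c^W=0$. This follows from Lemma 3(a), whose proof applies to every grading. So $\mathcal B$ has no elements of degree 1. Hence $\phi$ sends the Euler element of $H^{\rm sph}_\kappa$ to $\mathsf{eu}$ plus a constant, and $\phi$ preserves Euler weights.

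If $f\in\mathbb C[\mathfrak c]^W$ is homogeneous of degree $d$, then $\phi(f)-f$ has weight $d$ and filtration degree less than $d$. It is therefore zero.

Inverting the discriminant turns both algebras into $D(\mathfrak c^{\rm reg}/W)$, as one sees on symbols. So $\phi$ extends to an automorphism of this algebra that fixes all functions. Such an automorphism sends each vector field $v$ to $v+\gamma(v)$, for a closed regular 1-form $\gamma$. This is conjugation by $\psi=\exp\int\gamma$. ∎

## References

- [BLLT] M. Bulois, C. Lehn, M. Lehn, R. Terpereau, *Towards a symplectic version of the Chevalley restriction theorem*, Compos. Math. 153 (2017); arXiv:1604.04121.
- [BLNS] G. Bellamy, T. Levasseur, T. Nevins, J. T. Stafford, *Quantum Hamiltonian reduction for polar representations*, arXiv:2109.11467.
- [CB] W. Crawley-Boevey, *Normality of Marsden–Weinstein reductions for representations of quivers*, Math. Ann. 325 (2003).
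- [EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).
- [EGGO] P. Etingof, W. L. Gan, V. Ginzburg, A. Oblomkov, *Harish-Chandra homomorphisms and symplectic reflection algebras for wreath-products*, Publ. Math. IHÉS 105 (2007).
- [Go] I. Gordon, *A remark on rational Cherednik algebras and differential operators on the cyclic quiver*, Glasgow Math. J. 48 (2006).
- [Jo] A. Joseph, *On a Harish-Chandra homomorphism*, C. R. Acad. Sci. Paris 324 (1997).
- [Ka] J. Katz, *Polarization algebras and the geometry of commuting varieties*, arXiv:2504.03034.
- [Kac] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge, 1990.
- [Lo] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, Selecta Math. 28 (2022).
- [LS] T. Levasseur, J. T. Stafford, *Invariant differential operators and an homomorphism of Harish-Chandra*, J. Amer. Math. Soc. 8 (1995).
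- [Ob] A. Oblomkov, *Deformed Harish-Chandra homomorphism for the cyclic quiver*, Math. Res. Lett. 14 (2007).
- [Sp] T. A. Springer, *Regular elements of finite reflection groups*, Invent. Math. 25 (1974).
- [St] R. Steinberg, *Endomorphisms of Linear Algebraic Groups*, Mem. Amer. Math. Soc. 80 (1968).
- [Te] E. Tevelev, *On the Chevalley restriction theorem*, J. Lie Theory 10 (2000).
- [Vi] È. B. Vinberg, *The Weyl group of a graded Lie algebra*, Math. USSR-Izv. 10 (1976).
- [Wa] N. Wallach, *Invariant differential operators on a reductive Lie algebra and Weyl group representations*, J. Amer. Math. Soc. 6 (1993).
- [We] H. Weyl, *The Classical Groups*, Princeton, 1939.
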